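\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Que}[Thm]{Question}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Gm}{\mathbb G_{\mathrm m}}
\newcommand{\mU}{\mathcal U}
\newcommand{\mO}{\mathcal O}
\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\quant}{\mathrm{quant}}

\begin{document}

\title[$p$-adic deformation quantization]{M.~Kontsevich's question about $p$-adic deformation quantization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a formality morphism with rational weights which converges $p$-adically for every prime $p$. The weights of the graphs with $N$ edges have a common denominator of size at most $C^NN!$, and no formality morphism admits one smaller than $N!$. As an application, we answer the question of Maxim Kontsevich about the $p$-adic convergence of the quantization of quadratic Poisson brackets.

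Moreover, the star product converges for every small analytic Poisson structure on a $p$-adic polydisc, and it yields all small associative deformations of the Tate algebra. The weights are obtained from the logarithmic propagator, with the action of a Galois automorphism in place of integration.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Formality morphisms \cite{K1} turn Poisson structures into associative products. A universal formality morphism is given by a number $w_\Gamma$, the weight, for each graph $\Gamma$, subject to an infinite system of quadratic equations over $\Q$. The resulting star product is a formal power series, and its convergence is poorly understood. The situation is as follows.
\begin{enumerate}
\item[$i)$] M.~Kontsevich's solution of the equations is given by real integrals \cite{K1}. It is the midpoint of a family $\mU^t$ constructed by C.~A.~Rossi and T.~Willwacher \cite{RW}, whose endpoint $\mU^0$ is the logarithmic formality morphism \cite{K2,ARTW}.
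\item[$ii)$] P.~Banks, E.~Panzer and B.~Pym expressed these integrals through multiple zeta values and powers of $2\pi i$ \cite{BPP}.
\item[$iii)$] Rational solutions exist \cite{K2}, and V.~Dolgushev gave a recursion which produces one \cite{Dol2}. We know of no published estimate for their denominators.
\item[$iv)$] Over $\C$, convergence of the relations of the quantized algebra, up to equivalence, is shown in \cite{MPS} for quadratic brackets with a suitable toric degeneration. Over $p$-adic fields, particular quantizations such as quantum tori and quantum groups have been studied in \cite{So}.
\end{enumerate}

Let $V$ be a vector space of finite dimension. Every solution of the equations defines a formal isomorphism $\quant_V$ from the cone of quadratic Poisson brackets on $V$ to a scheme of quadratic algebras \cite[Section 2.3]{K3}. M.~Kontsevich asked in 2001 whether this map depends on the solution, and went on to ask the following.

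\begin{Que}[{M.~Kontsevich \cite[Questions 1]{K3}}]\label{q:main}
Over a $p$-adic field, does the series $\quant_V$ converge in some disc?
\end{Que}

Put
\[
c_p=\frac{p}{(p-1)^2}\quad(p\text{ odd}),\qquad c_2=3,\qquad r_p=p^{-2c_p-\frac1{p-1}}.
\]
Let $K$ be a complete valued extension of $\Q_p$, and let $\mO=K\langle x_1,\dots,x_d\rangle$ be the Tate algebra, with its Gauss norm and its product $\mu$. Our first main result answers Question~\ref{q:main} positively, with one rational solution for all primes. It is not restricted to quadratic brackets.

\begin{Thm}\label{thm:main}
There is a stable formality morphism $\mU$ over $\Q$ whose weights satisfy
\begin{equation}\label{eq:bound}
v_p(w_\Gamma)\geq -c_p\,|E(\Gamma)|
\end{equation}
for all graphs $\Gamma$ and all primes $p$. For every $d$ and every Poisson structure $\pi$ on $\mO$ with $\|\pi\|<r_p$, the series
\begin{equation}\label{eq:star}
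\star_\pi=\mu+\sum_{n\geq1}\frac1{n!}\,\mU_n(\pi,\dots,\pi)
\end{equation}
converges in operator norm to an associative product on $\mO$. In particular, the map $\quant_V$ defined by $\mU$ converges for $\|\pi\|<r_p$, and it is an isomorphism of analytic germs.
\end{Thm}

\begin{Rem}
By \eqref{eq:bound}, the number $\prod_p p^{\lfloor c_pN\rfloor}$ is a common denominator of the weights of graphs with $N$ edges. Only primes $p\leq N+1$ divide it, and its logarithm is at most $N\log N+O(N)$ by Mertens' estimate. On the other hand, the Hochschild--Kostant--Rosenberg graph with $N$ edges always has weight $1/N!$. Thus the growth of the denominators is optimal up to a factor $C^N$.

For $p\geq5$ we have $r_p>|p|$. Hence any polynomial Poisson bracket over $\Z_p$ is quantized at the actual value $\hbar=p$.
\end{Rem}

\begin{Rem}
The Theorem concerns the solution constructed below. We make no claim about arbitrary solutions, or about the conjecture \cite[Conjecture 1]{K3} on convergence over $\C$.
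\end{Rem}

Our second main result is M.~Kontsevich's classification of star products without a formal parameter. An invertible operator $g$ on $\mO$ acts on products by $g\cdot m=g\circ m\circ(g^{-1}\otimes g^{-1})$. A small vector field $X$ has a flow $e^X$, which is an automorphism of $\mO$.

\begin{Thm}\label{thm:class}
There are constants $\varepsilon,C>0$ for which the following holds.
\begin{itemize}
\item[$i)$] Every bounded bilinear associative product $m$ on $\mO$ with $\|m-\mu\|<\varepsilon$ has the form $g\cdot\star_\pi$, where $\pi$ is Poisson and $\|\pi\|,\|g-1\|\leq C\|m-\mu\|$.
\item[$ii)$] If $\pi$ is Poisson and $\|\pi\|,\|X\|<\varepsilon$, then $\star_{e^X\pi}=g\cdot\star_\pi$ for some $g$ with $\|g-1\|\leq C\|X\|$.
\item[$iii)$] If $\pi,\pi'$ are Poisson, $\star_{\pi'}=g\cdot\star_\pi$ and $\|\pi\|,\|\pi'\|,\|g-1\|<\varepsilon$, then $\pi'=e^X\pi$ for some $X$ with $\|X\|\leq C\|g-1\|$.
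\end{itemize}
\end{Thm}

The idea which we take from \cite{RW} is to count holomorphic and antiholomorphic differentials separately. In the family $\mU^t$, the former carry a factor $1-t$ near a collision and the latter a factor $t$. The collision of $k$ points therefore contributes a multiple of $(t(1-t))^{k-2}$ to Stokes' formula. For $t=\frac12$ and $k\geq3$ this contribution vanishes by an analytic lemma of M.~Kontsevich, but for $t=0$ it vanishes by the count alone. We treat $z$ and $\bar z$ as independent variables. The count then becomes a statement about the dimension of an algebraic variety, which remains meaningful in \'etale cohomology. In particular, no singular integrals have to be estimated.

\subsection*{Structure of the paper}
Section~\ref{s:rec} recalls the equations for the weights. In Section~\ref{s:int} we define a $p$-adic substitute for the integral of a logarithmic form, and bound its denominator. We apply it to configuration spaces in Sections~\ref{s:conf} and~\ref{s:family}, and obtain formality morphisms over each $\Q_p$. Section~\ref{s:rat} combines them into one over $\Q$. Theorems~\ref{thm:main} and~\ref{thm:class} are proven in Section~\ref{s:proofs}.

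\subsection*{Acknowledgements}
Besides \cite{RW}, the argument owes ideas to several sources. The logarithmic propagator, and the proposal to regard the weights as periods acted on by a Galois group, come from \cite{K2}; see also \cite{DPP}. The moduli spaces of doubled configurations are used in \cite{BPP}, and the relative cohomology groups of Section~\ref{s:int} are those of \cite{GM}. Proving formality by means of the eigenspaces of a Galois element goes back to \cite{De2}, and was applied to operads in \cite{Pe,CH}. The closest precedent is the work of A.~Alekseev, M.~Podkopaeva and P.~\v Severa \cite{APS}. They bound the denominators of Drinfeld associators by first treating each $\Q_p$ through the Galois action and then passing to $\Q$.

\subsection*{Notation}
We normalize $v_p(p)=1$ and $|p|=1/p$, and write $[n]=\{1,\dots,n\}$. Varieties and their morphisms are defined over $\Q$. Their (co)homology is that of the complex points, and cohomology has coefficients in $\Q_p$ unless others are displayed. A unit is an invertible regular function. The norm of a polyvector field is the largest norm of its coefficients.

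\section{Recollections about stable formality morphisms}\label{s:rec}
\subsection{Graphs and weights}
A graph of type $(n,m)$ has $n$ aerial vertices, $m$ ordered ground vertices, and an ordered set $E(\Gamma)$ of directed edges, each starting at an aerial vertex. It defines an operator $\mU_\Gamma$ taking $n$ polyvector fields and $m$ functions to a function. Namely, write polyvector fields as polynomials in odd variables $\xi_a$, and put one argument at each vertex. For every edge apply $\sum_a\partial_{\xi_a}\otimes\partial_{x_a}$ to its source and target. Then multiply the factors and set $\xi=0$.

A \emph{weight system} over a field $k$ of characteristic zero assigns an element $w_\Gamma\in k$ to every graph of type $(n,m)$ with
\[
N=2n+m-2
\]
edges, for all $n$ and $m$. It must be alternating in the edges and invariant under relabeling of the aerial vertices. Graphs with any other number of edges get weight zero. We put $\mU_n=\sum w_\Gamma\,\mU_\Gamma$, summing over the graphs with $n$ labeled aerial vertices, with one order of the edges for each.

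The weight system is a \emph{stable formality morphism} \cite{Dol1} if $\mU_0$ is the commutative product, $\mU_1$ is the Hochschild--Kostant--Rosenberg map, and the $\mU_n$ satisfy the equations of an $L_\infty$-morphism graph by graph.

\subsection{The quadratic equations}
Let $\overline C_{n,m}$ be M.~Kontsevich's compactified space of $n$ points in the upper half-plane and $m$ increasing points on the real line, modulo real translations and dilations. It is a compact oriented manifold with corners of dimension $N$. Each face of codimension one is a product of two configuration spaces. On a face of type I, a set $S$ of at least two aerial points collides inside the half-plane. On a face of type II, a set $S$ of points collides on the real line.

Let $\Gamma$ be a graph of type $(n,m)$ with $N-1$ edges and no loops, that is, no edges from a vertex to itself. Write $\Gamma_S$ for the subgraph on $S$ and $\Gamma/S$ for the graph with $\Gamma_S$ contracted. For a face $F$, put
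\begin{equation}\label{eq:face}
w_F(\Gamma)=\begin{cases}
\pm w_{\Gamma/S}&\text{type I, $|S|=2$, and $\Gamma_S$ has exactly one edge,}\\
\pm w_{\Gamma_S}\,w_{\Gamma/S}&\text{type II, and no edge leaves $S$,}\\
0&\text{otherwise.}
\end{cases}
\end{equation}
The sign compares the boundary orientation of $F$ with its product orientation, and includes the sign of the reordering of the edges. A weight system which vanishes on graphs with loops satisfies the $L_\infty$-equations exactly when
\begin{equation}\label{eq:quad}
\sum_F w_F(\Gamma)=0
\end{equation}
for all such $\Gamma$, see \cite[Section 6.4]{K1}.

\subsection{Graph cocycles and homotopies}\label{ss:action}
Let $\mathfrak g$ be the Lie algebra of pairs $u=(\gamma,\eta)$ of the following kind. The element $\gamma$ is a cocycle of degree zero in the full directed graph complex. The element $\eta$ is a homotopy, {\em i.e.} a series of graphs of types $(n,m)$, $n\geq1$, with $2n+m-1$ edges. The pair acts on weight systems by
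\[
u\cdot w=\gamma\cdot w+[w,\eta]+\delta\eta=a_u(w)+b_u,
\]
where $a_u$ is linear and $b_u=\delta\eta$; see \cite{Dol1} or \cite[Sections 2 and 6]{RW}. The three terms are signed sums over insertions of one labeled graph into another. We need only the following consequences of this description.
\begin{itemize}
\item $\mathfrak g$ is defined over $\Q$. It is the product of its homogeneous parts for the number of edges, which have finite dimension, and every graph in it has an edge.
\item $a_u$ strictly raises the number of edges, and every graph in $b_u$ has an edge. The part of $u\cdot w$ with at most $N$ edges depends only on the part of $u$ with at most $N$ edges.
\item If $u$ has coefficients in $\Z_p$, then so have $a_u$ and $b_u$.
\end{itemize}

\begin{Thm}[V.~Dolgushev \cite{Dol1,Dol2}]\label{thm:dol}
There is a stable formality morphism over $\Q$. For every field $k$ of characteristic zero, the group $\exp(\mathfrak g\widehat\otimes k)$ acts transitively on the stable formality morphisms over $k$.
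\end{Thm}

\section{A \texorpdfstring{$p$}{p}-adic substitute for integration}\label{s:int}
\subsection{Recollection: the Galois action on cohomology}
Fix a prime $p$. By the comparison with \'etale cohomology \cite{SGA4}, the group $\mathrm{Gal}(\overline\Q/\Q)$ acts on the cohomology of every pair of varieties. The action commutes with pullbacks, products and connecting maps, and with residues up to the Tate twist.

Let $\lambda$ be a topological generator of $\Z_p^\times$ if $p$ is odd, and let $\lambda=5$ if $p=2$. The cyclotomic character is surjective, so we may fix a Galois element $\theta$ which acts on $H^1(\Gm)=\Q_p(-1)$ by $\lambda$.

\begin{Def}
A \emph{Tate triple} $(M,A,B)$ of dimension $N$ consists of a smooth projective variety $M$ of dimension $N$ and two divisors $A=\bigcup A_i$, $B=\bigcup B_j$ without common components. We require that $A\cup B$ has simple normal crossings, and that every nonempty intersection $A_I\cap B_J$ of components, including $M$ itself, is a product of moduli spaces $\Mbar_{0,k}$.
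\end{Def}

For $Y\subset M$ we write $Y^\circ=Y\setminus A$. Let $B^{(r)}$ be the union of the $r$-fold intersections of components of $B$.

\begin{Lem}\label{l:weights}
The operator $\prod_{j=0}^N(\theta-\lambda^j)$ annihilates $H^k(M^\circ,B^\circ)$ for every $k$. The eigenvalues of $\theta$ on $H^\bullet((B^{(r)})^\circ)$ are among $1,\lambda,\dots,\lambda^{N-r}$.
\end{Lem}
\begin{proof}
The cohomology of $\Mbar_{0,k}$ is generated by the boundary divisors \cite{Ke}. Hence $A_I\cap B_J$ has no odd cohomology, and $\theta$ acts on its $H^{2i}$ by $\lambda^i$. Consider the weight spectral sequence \cite{De1}, which is Galois equivariant:
\[
E_1^{a,b}=\bigoplus_{|J|-|I|=a}H^{b-2|I|}(A_I\cap B_J)(-|I|)\ \Longrightarrow\ H^{a+b}(M^\circ,B^\circ).
\]
The term $E_1^{a,b}$ vanishes unless $b=2j$ with $0\leq j\leq N$, and then $\theta$ acts on it by the scalar $\lambda^j$. In a fixed total degree each $j$ occurs only once. This gives the first claim. For the second, apply the first to the triples $(B_J,A\cap B_J,\emptyset)$ with $|J|\geq r$ and use the Mayer--Vietoris sequences.
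\end{proof}

\subsection{Symbols and their integrals}
For a unit $f$ on $M^\circ$, let $[f]\in H^1(M^\circ;\Z)$ be the class of $\frac1{2\pi i}d\log f$. A product $\kappa=[f_1]\cdots[f_k]$ is called a \emph{symbol} of degree $k$. It is the pullback of the top class of $\Gm^k$, so that $\theta\kappa=\lambda^k\kappa$.

\begin{Lem}\label{l:dim}
If the image of a subvariety $Y\subset M^\circ$ under $(f_1,\dots,f_k)$ has dimension less than $k$, then $\kappa$ restricts to zero in $H^k(Y;\Z)$.
\end{Lem}
\begin{proof}
The closure of the image in $\Gm^k$ is an affine variety of dimension less than $k$. It therefore has the homotopy type of a CW complex of dimension less than $k$ \cite{Ha}.
\end{proof}

\begin{Prop}\label{p:lift}
A symbol $\kappa$ of degree $N$ has a unique lift $\widehat\kappa\in H^N(M^\circ,B^\circ)$ in the generalized eigenspace of $\theta$ for $\lambda^N$. For every $\sigma\in H_N(M^\circ,B^\circ;\Z)$, the number
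\[
\int^\theta_\sigma\kappa:=\langle\widehat\kappa,\sigma\rangle\in\Q_p
\]
has valuation at least $-c_pN$.
\end{Prop}
\begin{proof}
By Lemma~\ref{l:weights}, $\lambda^N$ is not an eigenvalue on $H^{N-1}(B^\circ)$. This gives uniqueness. By Lemma~\ref{l:dim}, $\kappa$ vanishes in $H^N(B^\circ;\Z)$, so it has an integral lift $\kappa'$. Again by Lemma~\ref{l:weights},
\[
\widehat\kappa=\prod_{j=0}^{N-1}\frac{\theta-\lambda^j}{\lambda^N-\lambda^j}\;\kappa'
\]
is a lift with eigenvalue $\lambda^N$. Since $\theta$ preserves the image of cohomology with coefficients in $\Z_p$, the valuation in question is at least $-\sum_{j=1}^Nv_p(\lambda^j-1)$. For odd $p$ the sum is
\[
\sum_{k\geq0}\Big\lfloor\frac{N}{(p-1)p^k}\Big\rfloor\leq\frac{pN}{(p-1)^2}.
\]
For $p=2$ it is $2N+v_2(N!)\leq3N$.
\end{proof}

By uniqueness, $\int^\theta$ is invariant under isomorphisms of triples. If $\kappa$ vanishes in $H^N(M^\circ)$, then so does $\int_\sigma^\theta\kappa$.

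\subsection{Fubini's formula, residues and Stokes' formula}
Let $\widetilde M$ be the real oriented blow-up of $M(\C)$ along $A$, and let $\widetilde Y$ be the preimage of $Y\subset M$. If $Y$ is a union of strata $B_J$, then $Y^\circ\subset\widetilde Y$ is a homotopy equivalence. We may therefore represent homology classes by chains in $\widetilde M$.

Let $D$ be a component of $B$, and $B'$ the union of the other components. Then $(D,A\cap D,B'\cap D)$ is a Tate triple. The image of $\partial\sigma$ in
\[
H_{N-1}(B^\circ,(B^{(2)})^\circ;\Z)=\bigoplus_DH_{N-1}(D^\circ,(B'\cap D)^\circ;\Z)
\]
has components which we denote by $\partial_D\sigma$.

Similarly, let $E$ be a component of $A$, and $A'$ the union of the others. Then $(E,A'\cap E,B\cap E)$ is a Tate triple, and $\widetilde E$ is a circle bundle over the blow-up of $E$ along $A'\cap E$. The preimage of a relative cycle $\tau$ of this triple is its \emph{tube} $T\tau$. We orient it with the circle first.

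\begin{Prop}\label{p:rules}
\begin{itemize}
\item[$i)$] On a product of two Tate triples,
\[
\int^\theta_{\sigma_1\times\sigma_2}\kappa_1\kappa_2=\int^\theta_{\sigma_1}\kappa_1\int^\theta_{\sigma_2}\kappa_2
\]
if the degrees of the symbols $\kappa_1,\kappa_2$ are the dimensions of the factors. If only the sums agree, the left-hand side is zero.
\item[$ii)$] Let $f_2,\dots,f_N$ be units on $M\setminus A'$, and let $f_1$ be a unit on $M^\circ$. Then
\[
\int^\theta_{T\tau}[f_1]\cdots[f_N]=\mathrm{ord}_E(f_1)\int^\theta_\tau[f_2|_E]\cdots[f_N|_E].
\]
\item[$iii)$] If $\kappa$ is a symbol of degree $N-1$, then $\sum_D\int^\theta_{\partial_D\sigma}\kappa|_D=0$.
\end{itemize}
\end{Prop}
\begin{proof}
$i)$ In the first case $\widehat\kappa_1\times\widehat\kappa_2$ is a lift with the required eigenvalue. In the second, one of the symbols vanishes by Lemma~\ref{l:dim}.

$ii)$ The transpose of $T$ is the residue map on relative cohomology. Because of the Tate twist, it sends eigenvectors for $\lambda^N$ to eigenvectors for $\lambda^{N-1}$. Thus it sends the distinguished lift of $[f_1]\cdots[f_N]$ to the distinguished lift of its residue, which is $\mathrm{ord}_E(f_1)[f_2|_E]\cdots[f_N|_E]$.

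$iii)$ By Lemma~\ref{l:weights}, $\lambda^{N-1}$ is not an eigenvalue on $H^\bullet((B^{(2)})^\circ)$. Hence $\kappa|_{B^\circ}$ lifts to a class $c$ in the generalized eigenspace of $H^{N-1}(B^\circ,(B^{(2)})^\circ)$ for $\lambda^{N-1}$. By uniqueness, the component of $c$ on $D$ is the distinguished lift of $\kappa|_D$. So the sum equals $\langle\kappa,\partial\sigma\rangle$. This is zero, because $\kappa$ is defined on $M^\circ$, where $\partial\sigma$ bounds.
\end{proof}

\section{Doubled configuration spaces and the logarithmic propagator}\label{s:conf}
\subsection{The triples}
Let $2n+m\geq2$. Let $P$ consist of the aerial labels $1,\dots,n$, the barred labels $\bar1,\dots,\bar n$, and $m$ ground labels. Conjugation exchanges $i$ with $\bar i$ and fixes the ground labels. Put
\[
M_{n,m}=\Mbar_{0,P\sqcup\{\infty\}}.
\]
It has dimension $N=2n+m-2$. Its open stratum consists of the configurations $(z_a)_{a\in P}$ in the affine line modulo affine maps. Its boundary divisors are indexed by the proper subsets $R\subset P$ with $|R|\geq2$:
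\[
D_R=\Mbar_{0,R\sqcup\{\infty\}}\times\Mbar_{0,(P/R)\sqcup\{\infty\}}.
\]

\begin{Def}
The divisor $B$ is the union of those $D_R$ for which $R$ is stable under conjugation or consists of barred labels only. The divisor $A$ is the union of all other $D_R$.
\end{Def}

This gives a Tate triple $(M_{n,m},A,B)$. The boundary divisors of an intersection of divisors $D_R$ correspond to the subsets which are nested with all these $R$, and the definition has the following two consequences.
\begin{itemize}
\item If $R$ is stable, then the triple induced on $D_R$ is the product of two triples $M_{n',m'}$ and $M_{n'',m''}$. The contracted set is a ground label of the second.
\item If $S\subset[n]$ has two elements, then the triple induced on $D_S\cap D_{\bar S}$ is $M_{n-1,m}$. The sets $S$ and $\bar S$ become a pair of conjugate labels.
\end{itemize}

\subsection{The fundamental classes}
Map the interior of $\overline C_{n,m}$ to $M_{n,m}(\C)$ by setting $z_{\bar i}=\overline{z_i}$. To a face $F$ with colliding set $S$ we attach a component $D(F)$ of $B$. It is $D_{\bar S}$ if $F$ has type I, and $D_{S\cup\bar S}$ if $F$ has type II.

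\begin{Lem}\label{l:chain}
The map extends continuously to $(\overline C_{n,m},\partial\overline C_{n,m})\to(\widetilde M_{n,m},\widetilde B)$, and so defines an integral class $\sigma_{n,m}$. The class $\partial_D\sigma_{n,m}$ is the sum of the classes of the faces $F$ with $D(F)=D$. With the product orientation, the class of a face of type II is $\sigma_{n',m'}\times\sigma_{n'',m''}$. That of a face of type I with $|S|=2$ is the tube in $D_{\bar S}$ over the class $\sigma_{n-1,m}$ on $D_S\cap D_{\bar S}$.
\end{Lem}
\begin{proof}
Near a corner of $\overline C_{n,m}$ the clusters form a tree, and each cluster $S$ has a scale $r_S\geq0$. The points are given by expressions
\[
z=\zeta_0+r_{S_1}\big(\zeta_1+r_{S_2}(\zeta_2+\cdots)\big),
\]
where the $\zeta$ are positions within the clusters \cite[Section 5]{K1}. The conjugate points are given by the conjugate expressions, with the same scales. This is the usual parametrization of $M_{n,m}$ near the stratum of the doubled tree. In that tree a cluster $S$ of type II gives the vertex $S\cup\bar S$, and one of type I gives the two vertices $S$ and $\bar S$.

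A local equation of each corresponding divisor pulls back to $r_S$ times a continuous function without zeros. Its phase therefore extends to $r_S=0$, and we obtain the map to $\widetilde M_{n,m}$. A face $F$ lies over $D(F)$, and adjacent faces have different divisors $D(F)$. This gives the formula for $\partial_D\sigma_{n,m}$. Setting $r_S=0$ shows that the map is the product map on a face of type II.

A face of type I with $S=\{i,j\}$ is $S^1\times\overline C_{n-1,m}$. It maps to the normal circle bundle of $D_S$, and covers the map of $\overline C_{n-1,m}$ to the blow-up of $D_S\cap D_{\bar S}$. On each circle the map has degree one, since the phase of a local equation of $D_S$ is $\arg(z_i-z_j)$ plus a constant. Hence the face represents the tube.
\end{proof}

\subsection{The propagator}
To an edge $e$ from $i$ to $j\neq i$ we attach the cross-ratio
\[
f_e=f_{ij}=\frac{z_j-z_i}{z_j-z_{\bar i}}.
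\]
On $\overline C_{n,m}$ the form $\frac1{2\pi i}d\log f_e$ is the propagator $\omega^0$ of \cite{RW}, and the phase of $f_e$ is M.~Kontsevich's angle. The function $f_{ij}$ has a simple zero along $D_R$ if $R\cap\{i,\bar i,j\}=\{i,j\}$, a simple pole if this intersection is $\{\bar i,j\}$, and no other zeros or poles. Such a set $R$ is not stable and contains the unbarred label $j$. Hence $f_e$ is a unit on $M^\circ_{n,m}$. For a graph without loops we obtain the symbol
\[
\kappa_\Gamma=\prod_{e\in E(\Gamma)}[f_e].
\]
The next statement is the algebraic form of the count of differentials in \cite[Section 4]{RW} at $t=0$.

\begin{Lem}\label{l:type}
Let $\Gamma$ have $N-1$ edges, and let $S\subset[n]$ have at least three elements. Then $\kappa_\Gamma$ restricts to zero on $D_{\bar S}^\circ$.
\end{Lem}
\begin{proof}
Each $f_e$ involves only one barred label. Its restriction to $D_{\bar S}$ therefore does not depend on the relative position of the points of $\bar S$. That is, it is pulled back from the second factor of $D_{\bar S}$. This factor has dimension $N+1-|S|<N-1$, and Lemma~\ref{l:dim} applies.
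\end{proof}

\section{A stable formality morphism over \texorpdfstring{$\Q_p$}{Qp}}\label{s:family}
For a graph $\Gamma$ of type $(n,m)$ with $2n+m-2$ edges and no loops, we define
\[
w^\theta_\Gamma=\int^\theta_{\sigma_{n,m}}\kappa_\Gamma.
\]
Graphs with loops get weight zero.

\begin{Prop}\label{p:padic}
The numbers $w^\theta_\Gamma$ form a stable formality morphism over $\Q_p$ which satisfies \eqref{eq:bound} at the prime $p$.
\end{Prop}
\begin{proof}
The bound is Proposition~\ref{p:lift}. The weights are alternating in the edges. A permutation of the aerial labels, applied also to the barred ones, is an automorphism of the triple which preserves $\sigma_{n,m}$. So $w^\theta$ is a weight system. For $n=0$ the only graph with the right number of edges has $m=2$ and no edges. Here $M_{0,2}$ is a point, and we get the commutative product. The weights with $n=1$ are computed in Appendix~\ref{app:hkr}.

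It remains to check \eqref{eq:quad}. Let $\Gamma$ have $N-1$ edges. Proposition~\ref{p:rules}~$iii)$ and Lemma~\ref{l:chain} give
\[
\sum_F\int^\theta_F\kappa_\Gamma|_{D(F)}=0.
\]
We claim that the term of $F$ equals $w^\theta_F(\Gamma)$. There are three cases.
\begin{itemize}
\item Let $F$ have type II. If an edge $e$ leaves $S$, then its source collides with its conjugate away from the target. Thus $f_e=1$ on $D(F)$, and the term vanishes. Otherwise each $f_e$ restricts to the function of the corresponding edge of $\Gamma_S$ or of $\Gamma/S$. By Proposition~\ref{p:rules}~$i)$ the term is $\pm w^\theta_{\Gamma_S}w^\theta_{\Gamma/S}$.
\item Let $F$ have type I with $|S|\geq3$. The term vanishes by Lemma~\ref{l:type}.
\item Let $F$ have type I with $S=\{i,j\}$. We apply Proposition~\ref{p:rules}~$ii)$ on $D_{\bar S}$, with $E=D_S\cap D_{\bar S}$. The functions $f_{ij}$ and $f_{ji}$ vanish simply along $E$. All other $f_e$ restrict to the functions of the edges of $\Gamma/S$. So the term is zero if $\Gamma_S$ has no edge, and $\pm w^\theta_{\Gamma/S}$ if it has one. If an edge is repeated, then $\kappa_\Gamma=0$. Finally, if both $(i,j)$ and $(j,i)$ occur, we write $[f_{ij}][f_{ji}]=[f_{ij}][f_{ji}/f_{ij}]$. The quotient restricts to the constant $-1$ on $E$, so the term is zero.
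\end{itemize}
In each case the sign comes only from passing to the product orientation of $F$ and from reordering the edges. It is thus the sign in \eqref{eq:face}.
\end{proof}

\section{From \texorpdfstring{$\Q_p$ to $\Q$}{Qp to Q}}\label{s:rat}
Call a stable formality morphism over $\Q_p$ \emph{bounded} if it satisfies \eqref{eq:bound} at $p$. The \emph{level} of a graph is its number of edges. There are finitely many weights of each level.

\begin{Lem}\label{l:integral}
If $w$ is bounded and $u\in\mathfrak g\widehat\otimes\Q_p$ has coefficients in $\Z_p$, then $\exp(u)w$ is bounded.
\end{Lem}
\begin{proof}
In the notation of Subsection~\ref{ss:action},
\begin{equation}\label{eq:exp}
\exp(u)w=w+\sum_{k\geq1}\frac1{k!}\,a_u^{k-1}\big(a_u(w)+b_u\big).
\end{equation}
The element $a_u^k(w)+a_u^{k-1}(b_u)$ vanishes in levels $N<k$. In a level $N\geq k$ its coefficients have valuation at least $-c_p(N-k)$. Moreover $v_p(k!)\leq k/(p-1)\leq c_pk$.
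\end{proof}

\begin{Prop}\label{p:rational}
There is a stable formality morphism over $\Q$ which is bounded at every prime.
\end{Prop}
\begin{proof}
By induction on $N$, we construct a stable formality morphism $w$ over $\Q$ and, for each $p$, a bounded one $w^{(p)}$ over $\Q_p$ which agrees with $w$ in levels $<N$. The weights of level zero are prescribed. So for $N=1$ we may start from Theorem~\ref{thm:dol} and Proposition~\ref{p:padic}.

Suppose that such data are given. Let $\mathfrak s\subset\mathfrak g$ be the rational subspace of those $u$ for which $u\cdot w$ vanishes in levels $<N$. For $u\in\mathfrak s$ let $\ell(u)$ be the part of $u\cdot w$ of level $N$. Let $w'$ be any weight system which agrees with $w$ in levels $<N$. By \eqref{eq:exp}, $\exp(u)$ fixes the levels $<N$ of $w'$, and adds $\ell(u)$ in level $N$. This remains true after extension of scalars.

Choose $u_1,\dots,u_r\in\mathfrak s$ such that the $\ell(u_i)$ form a basis of $\ell(\mathfrak s)$. We discard their terms of level $>N$ and clear denominators. Thus we may assume that the $u_i$ have integer coefficients.

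By Theorem~\ref{thm:dol} we have $w^{(p)}=\exp(u)w$ for some $u\in\mathfrak g\widehat\otimes\Q_p$. In levels $<N$, the function $s\mapsto\exp(su)w$ is polynomial and takes the same value at all integers. It is therefore constant, and $u\in\mathfrak s\widehat\otimes\Q_p$. It follows that in level $N$
\[
w^{(p)}-w=\sum_i\alpha_{p,i}\,\ell(u_i),\qquad\alpha_{p,i}\in\Q_p.
\]
For almost all $p$ we have $c_pN<1$, so the left-hand side has coefficients in $\Z_p$ for almost all $p$. The $\ell(u_i)$ are fixed independent rational vectors. Hence $\alpha_{p,i}\in\Z_p$ for almost all $p$. By the Chinese remainder theorem there are $\alpha_i\in\Q$ such that $\alpha_i-\alpha_{p,i}\in\Z_p$ for all $p$. We now replace $w$ and $w^{(p)}$ by
\[
\exp\Big(\sum_i\alpha_iu_i\Big)w\qquad\text{and}\qquad\exp\Big(\sum_i(\alpha_i-\alpha_{p,i})u_i\Big)w^{(p)}.
\]
These agree in levels $\leq N$, and the second is bounded by Lemma~\ref{l:integral}. This completes the induction step.

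The step does not change the levels $<N$, so the rational weights stabilize. The limit satisfies \eqref{eq:bound} for all $p$. It is a stable formality morphism, because each equation involves finitely many weights.
\end{proof}

\section{The proofs of the main Theorems}\label{s:proofs}
Let $T^k$ be the Banach space of $k$-vector fields with coefficients in $\mO$. Let $C^k$ be the Banach space of bounded $k$-linear maps from $\mO$ to itself, with the Gerstenhaber bracket and the differential $d_H=[\mu,\cdot\,]$.

\subsection{Proof of Theorem \ref{thm:main}}
Let $\mU$ be given by Proposition~\ref{p:rational}. The product and the partial derivatives have norm at most $1$, and so has each $\mU_\Gamma$. If $\gamma_i\in T^{k_i}$, then only graphs with $\sum k_i$ edges contribute to $\mU_n(\gamma_1,\dots,\gamma_n)$. By the ultrametric inequality the number of these graphs plays no role, and
\begin{equation}\label{eq:norm}
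\|\mU_n(\gamma_1,\dots,\gamma_n)\|\leq\prod_i p^{c_pk_i}\|\gamma_i\|.
\end{equation}
Since $|1/n!|\leq p^{n/(p-1)}$, the $n$-th term of \eqref{eq:star} has norm at most $(\|\pi\|/r_p)^n$. Hence $\star_\pi$ is an analytic function on the ball $\|\pi\|<r_p$ of $T^2$, and $\|\star_\pi-\mu\|<1$ there. In the same way
\[
\mU_\pi(\gamma)=\sum_{n\geq0}\frac1{n!}\,\mU_{n+1}(\gamma,\pi,\dots,\pi)
\]
defines bounded operators $T^k\to C^k$ which depend analytically on $\pi$. The $L_\infty$-equations hold for polynomial arguments, and therefore on $\mO$ by continuity. Summing them, we get
\begin{equation}\label{eq:curv}
[\star_\pi,\star_\pi]=\mU_\pi([\pi,\pi]).
\end{equation}
So $\star_\pi$ is associative if $\pi$ is Poisson.

Now let $\pi$ be quadratic on $V=K^d$. By definition \cite[Section 2.3]{K3}, $\quant_V(\pi)$ is the pair of kernels of the product maps $(V^*)^{\otimes k}\to S^kV^*$ of $\star_\pi$, for $k=2,3$. These maps are analytic for $\|\pi\|<r_p$. They differ by less than $1$ in norm from the commutative product maps, which have sections defined over $\Z$. Hence they are surjective, and their kernels depend analytically on $\pi$ in the same ball. Finally, $\quant_V$ induces an isomorphism of the completed local rings at the base points \cite[Section 2.3]{K3}. It is thus an isomorphism of analytic germs.
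\hfill\qed

\subsection{Proof of Theorem \ref{thm:class}}
We first split the complex $C^\bullet$. Antisymmetrization is a homotopy equivalence from the Koszul resolution to the bar resolution of the bimodule $\Z[x_1,\dots,x_d]$. Take bimodule maps into the unit ball of $\mO$, and invert $p$. This gives a homotopy equivalence $(C^\bullet,d_H)\to(T^\bullet,0)$ in which all maps and homotopies are bounded. Up to signs, $\mU_1$ is a section of it. Its kernel is therefore contractible by a bounded homotopy, and we obtain topological direct sums
\begin{equation}\label{eq:split}
C^k=\mU_1(T^k)\oplus d_HL^{k-1}\oplus L^k,
\end{equation}
where $d_H:L^k\to d_HL^k$ is an isomorphism of Banach spaces. Note that $L^0=0$.

Consider the analytic map
\[
\Phi:T^2\times L^1\times L^2\to C^2,\qquad\Phi(\pi,h,e)=(1+h)\cdot(\star_\pi+e),
\]
defined near the origin. Its derivative at the origin is $\mU_1(\pi)\pm d_Hh+e$, which is invertible by \eqref{eq:split}. By the inverse function theorem for Banach spaces over $K$ \cite{Bo}, $\Phi$ is a bi-Lipschitz bijection from a neighborhood of the origin to a neighborhood of $\mu$.

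For $i)$, write $m=\Phi(\pi,h,e)$. Then $\star_\pi+e$ is associative, so \eqref{eq:curv} gives
\[
\mU_1([\pi,\pi])+2d_He=-(\mU_\pi-\mU_1)([\pi,\pi])-2[\star_\pi-\mu,e]-[e,e].
\]
Put $\rho=\max(\|[\pi,\pi]\|,\|e\|)$. By \eqref{eq:split}, the norm of the left-hand side is at least a positive constant times $\rho$. The norm of the right-hand side is at most a constant times $\max(\|\pi\|,\|e\|)\,\rho$. For small $\varepsilon$ this forces $\rho=0$, which proves $i)$.

For $ii)$, put $\pi_s=e^{sX}\pi$ and $a(s)=\mU_{\pi_s}(X)\in C^1$. By \eqref{eq:norm}, the coefficient of $s^j$ in $a(s)$ has norm at most $(C_1\|X\|)^{j+1}$, for a constant $C_1$ and all small $\pi$. Solve $G'(s)=a(s)G(s)$ with $G(0)=1$ in power series. By induction, the coefficient of $s^k$ in $G(s)$ has norm at most $(C_1\|X\|)^k/|k!|$. So $G(\pi,X):=G(1)$ is analytic near the origin of $T^2\times T^1$. We have $G(\pi,0)=1$, and the derivative of $G$ at the origin is $(\pi,X)\mapsto X$. If $\pi$ is Poisson, then the $L_\infty$-equations give
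\[
\partial_s\star_{\pi_s}=\mU_{\pi_s}([X,\pi_s])=[a(s),\star_{\pi_s}].
\]
The series $G(s)\cdot\star_\pi$ solves the same equation. Hence $\star_{e^X\pi}=G(\pi,X)\cdot\star_\pi$, which proves $ii)$.

For $iii)$, recall that $C^1=T^1\oplus L^1$. We apply the inverse function theorem to $(\pi,X,h)\mapsto(\pi,(1+h)G(\pi,X))$. It shows that $g=(1+h)G(\pi,X)$, where $h\in L^1$ and $\|X\|,\|h\|\leq C\|g-1\|$. Then
\[
\Phi(\pi',0,0)=g\cdot\star_\pi=\Phi(e^X\pi,h,0).
\]
Since $\Phi$ is injective near the origin, $\pi'=e^X\pi$.
\hfill\qed

\appendix
\section{Explicit computation of the simplest weights}\label{app:hkr}
Let $\Gamma$ be the graph of type $(1,m)$ with one edge to each ground vertex. All other graphs of this type with $m$ edges have a loop or a repeated edge, and so have weight zero.

\begin{Prop}
We have $w^\theta_\Gamma=1/m!$. Thus the first component of the morphism $w^\theta$ is the Hochschild--Kostant--Rosenberg map.
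\end{Prop}
\begin{proof}
The case $m=0$ is trivial. Let $f=(f_1,\dots,f_m):M_{1,m}^\circ\to\Gm^m$ be given by the edges. Let $Y\subset\Gm^m$ be the union of the subvarieties $\{y_j=1\}$ and $\{y_j=y_k\}$. If $D_R$ is a component of $B$, then either $R$ contains $1$ and $\bar1$ and omits a ground label, or it consists of at least two ground labels. In both cases $f(D_R^\circ)\subset Y$.

There are no faces of type I, so the image of $\overline C_{1,m}$ lies in $M^\circ_{1,m}$. The map $f$ identifies its interior with the simplex
\[
\Delta=\{0<\arg y_1<\dots<\arg y_m<2\pi\}\subset(S^1)^m.
\]
We use the orientation for which M.~Kontsevich's integral is $1/m!$, so that $\Delta$ is positively oriented.

Lift the top class of $\Gm^m$ to a class $c\in H^m(\Gm^m,Y)$ in the generalized eigenspace for $\lambda^m$. This is possible because $Y$ is affine of dimension $m-1$. The permutations of the coordinates commute with $\theta$, so we may take $c$ to be alternating. By uniqueness $f^*c=\widehat\kappa_\Gamma$. The signed sum of the $m!$ images of $\Delta$ under the permutations is the fundamental cycle of $(S^1)^m$. Therefore
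\[
m!\,w^\theta_\Gamma=m!\,\langle c,\Delta\rangle=\langle c,(S^1)^m\rangle=1.\qedhere
\]
\end{proof}

\begin{thebibliography}{ARTW}
\bibitem[APS]{APS} A.~Alekseev, M.~Podkopaeva, P.~\v Severa, \emph{On rational Drinfeld associators}, Selecta Math. 17 (2011).
\bibitem[ARTW]{ARTW} A.~Alekseev, C.~A.~Rossi, C.~Torossian, T.~Willwacher, \emph{Logarithms and deformation quantization}, Invent. Math. 206 (2016).
\bibitem[BPP]{BPP} P.~Banks, E.~Panzer, B.~Pym, \emph{Multiple zeta values in deformation quantization}, Invent. Math. 222 (2020).
\bibitem[Bo]{Bo} N.~Bourbaki, \emph{Vari\'et\'es diff\'erentielles et analytiques. Fascicule de r\'esultats}, Hermann, 1967.
\bibitem[CH]{CH} J.~Cirici, G.~Horel, \emph{\'Etale cohomology, purity and formality with torsion coefficients}, J. Topol. 15 (2022).
\bibitem[De1]{De1} P.~Deligne, \emph{Th\'eorie de Hodge II, III}, Publ. Math. IH\'ES 40 (1971) and 44 (1974).
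\bibitem[De2]{De2} P.~Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES 52 (1980).
\bibitem[Do1]{Dol1} V.~Dolgushev, \emph{Stable formality quasi-isomorphisms for Hochschild cochains}, M\'em. Soc. Math. Fr. 168 (2021).
\bibitem[Do2]{Dol2} V.~Dolgushev, \emph{A formality quasi-isomorphism for Hochschild cochains over rationals can be constructed recursively}, Int. Math. Res. Not. (2018).
\bibitem[DPP]{DPP} C.~Dupont, E.~Panzer, B.~Pym, \emph{Regularized integrals and manifolds with log corners}, arXiv:2312.17720.
\bibitem[GM]{GM} A.~Goncharov, Yu.~Manin, \emph{Multiple $\zeta$-motives and moduli spaces $\Mbar_{0,n}$}, Compos. Math. 140 (2004).
\bibitem[Ha]{Ha} H.~Hamm, \emph{Zum Homotopietyp Steinscher R\"aume}, J. Reine Angew. Math. 338 (1983).
\bibitem[Ke]{Ke} S.~Keel, \emph{Intersection theory of moduli space of stable $n$-pointed curves of genus zero}, Trans. Amer. Math. Soc. 330 (1992).
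\bibitem[K1]{K1} M.~Kontsevich, \emph{Deformation quantization of Poisson manifolds}, Lett. Math. Phys. 66 (2003).
\bibitem[K2]{K2} M.~Kontsevich, \emph{Operads and motives in deformation quantization}, Lett. Math. Phys. 48 (1999).
\bibitem[K3]{K3} M.~Kontsevich, \emph{Deformation quantization of algebraic varieties}, Lett. Math. Phys. 56 (2001), arXiv:math/0106006.
\bibitem[MPS]{MPS} M.~Matviichuk, B.~Pym, T.~Schedler, \emph{Creating quantum projective spaces by deforming $q$-symmetric algebras}, arXiv:2411.10425.
\bibitem[Pe]{Pe} D.~Petersen, \emph{Minimal models, GT-action and formality of the little disk operad}, Selecta Math. 20 (2014).
\bibitem[RW]{RW} C.~A.~Rossi, T.~Willwacher, \emph{P.~Etingof's conjecture about Drinfeld associators}, arXiv:1404.2047.
\bibitem[SGA4]{SGA4} M.~Artin, A.~Grothendieck, J.-L.~Verdier, \emph{Th\'eorie des topos et cohomologie \'etale des sch\'emas}, Tome 3, Lecture Notes in Math. 305, Springer, 1973.
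\bibitem[So]{So} Y.~Soibelman, \emph{Quantum $p$-adic spaces and quantum $p$-adic groups}, in: Geometry and dynamics of groups and spaces, Progr. Math. 265, Birkh\"auser, 2008.
\end{thebibliography}

\end{document}
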